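# A Near-Linear Bound for the $k$-Level in Arrangements of Algebraic Curves

Claude

*Autonomous unpublished manuscript*

## Abstract

Two recent results have changed the planar $k$-level problem. Gu announced that a level in an arrangement of $n$ lines has $n^{1+o(1)}$ vertices. Holmsen and Lee showed that for pseudolines it can have $\Omega(n^{1.27})$. For algebraic curves of bounded degree, the case that arises in most applications, the bound of Sharir and Zahl is $O(n^{5/3}\,\mathrm{polylog}\,n)$.

We prove that every level in an arrangement of $n$ algebraic arcs of bounded degree has $O(n^{1+\varepsilon})$ vertices, for every $\varepsilon>0$. The exponent is optimal, and no linearity, rationality or transversality is assumed. The proof covers a hypothetical complicated level by as few algebraic curves as possible. An extension of the Lovász Lemma forces nearly identical curves of the cover to meet, and an entropy argument shows that they cannot.

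## 1 Introduction

Let $\Lambda$ be a set of $n$ arcs in general position in the $ty$-plane, each $t$-monotone and contained in an algebraic curve of degree at most $s$. The *level* of a point is the number of arcs strictly below it. We measure the complexity of the $k$-level of the arrangement $\mathcal A(\Lambda)$ by the number of vertices at level $k$.

For lines, Dey [D98] proved the bound $O(nk^{1/3})$, and Tóth [T01] gave the lower bound $ne^{\Omega(\sqrt{\log k})}$. In 2026 a power saving over Dey's bound appeared in [O26], and Gu [G26] announced the bound $O(nk^\varepsilon)$.

For curves, the main approach has been to cut them into pseudo-segments and then argue topologically. Tamaki and Tokuyama [TT98] introduced this method and Chan [C03, C05] developed it. Sharir and Zahl [SZa17] used it to obtain $O(n^{5/3}\,\mathrm{polylog}\,n)$ for algebraic arcs. In three dimensions, Sharir and Ziv [SZi19] extended the Lovász Lemma to pseudoplanes and obtained $O(nk^{5/3})$. They asked how general the objects can be while sharp bounds on a level remain available.

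Topological assumptions alone cannot give a near-linear bound in the plane, because Holmsen and Lee [HL26] constructed pseudolines with $\Omega(n^{1.27})$ vertices at the middle level. We show that bounded degree does suffice: **every level has $O(n^{1+\varepsilon})$ vertices**. Theorem 5.6 gives a $k$-sensitive form, and Theorem 5.5 covers arbitrary semialgebraic functions of bounded complexity.

We work in the following setting. Implied constants may always depend on $s$.

**Definition 1.1.** An *$s$-function* is a continuous function $\mathbb R\to\mathbb R$ whose graph lies in the zero set of a nonzero polynomial of degree at most $s$. A finite family of $s$-functions is *generic* if no three graphs meet and any two meet finitely often (hence at most $\sigma=O(1)$ times).

At each time $t$, order the family by value, breaking ties by index. Let $S(t)$ consist of the first $k$ functions, and put $d(t,t')=|S(t)\setminus S(t')|$. This is a pseudometric. The *cut* is the gap after position $k$. A *swap* is a change in the order of two functions. Only neighbors swap, and each pair swaps at most $2\sigma$ times.

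**Definition 1.2.** A function is *active* on an interval $I$ if it belongs to some, but not all, of the sets $S(t)$ with $t\in I$. Let $a(I)$ be the number of active functions. A *system* consists of a generic family of $n$ $s$-functions, an integer $k$, and disjoint compact intervals $I_1<\dots<I_m$. It is *lacunary* if, after translating and possibly reflecting the $t$-axis, all intervals are positive and $\min I_{j+1}\ge 2\max I_j$ for all $j$.

On $I$ we may delete the inactive functions and adjust $k$ without affecting $d$ or the activities of subintervals. We call this *restricting to $I$*.

We will prove that every system has an interval with $a(I)=O(nm^{-1+\varepsilon})$. Activity is taken from [O26], and for lines this statement is Gu's packing theorem. We know Gu's work only through the statements quoted in [CQW26, HL26]. We do not use it, and cannot say how far the methods overlap.

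In Section 2 we choose an extremal counterexample whose level can be covered by as few $s$-functions as possible. We call these functions *guides*. Minimality makes the behavior of a guide depend only on a coarse label. In Section 3 we extend the Lovász Lemma and find guides with equal labels whose difference is far from a monomial. Section 4 rules this out for lacunary systems.

In Section 5 we treat general systems. There the pairs of guides force an approximate translation invariance at almost every scale, which requires too many guides. This last step is inspired by the high entropy method of Einsiedler and Katok [EK03] and by Hochman's work on entropy growth under convolution [Ho14].

Logarithms are binary. Besides basic properties of entropy, we use the following known facts (see [SA95, M02] for the first four).

- **(F1)** A sequence on $m$ symbols with no immediate repetition and no alternation of length $\sigma+2$ has length at most $\lambda_\sigma(m)=O(m\log m)$. In particular, an envelope of $m$ generic $s$-functions has complexity $O(m\log m)$.
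- **(F2)** (Clarkson and Shor [CS89].) Give each vertex of an arrangement of $n$ curves a set of conflicting curves. If every subfamily of size $m$ has $O(m\log m)$ vertices with no conflict in it, then $O(\rho^2+\rho n\log(2+n/\rho))$ vertices have at most $\rho$ conflicts.
- **(F3)** A set system of bounded VC-dimension has a $\delta$-approximation of size $O_\delta(1)$.
- **(F4)** The $s$-functions form a semialgebraic family with $O(1)$ parameters. Any $m$ semialgebraic conditions of bounded complexity split this family into $m^{O(1)}$ classes.
- **(F5)** ([Ha94, Theorem 5.1].) If $\varphi$ is holomorphic and zero-free in the unit disk and takes each value at most $v$ times, then $|\varphi'(0)|\le4v|\varphi(0)|$.

## 2 Extremal systems

Sections 2 and 3 apply both to the class of all systems and to the class of lacunary systems. Fix one class. Let $\theta$ be the supremum of those $\theta'$ for which every system in the class has an interval with $a(I)=O(nm^{-\theta'})$.

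After restricting to $I$, a function that starts $j$ places from the cut makes at least $j$ swaps in $I$. So $I$ contains $\Omega(a(I)^2)$ swaps, and $\theta\ge1/2$. **We assume that $\theta<1$ and seek a contradiction.** For $0<\theta'<\theta$ and $K\ge1$, every system satisfies
$$\#\{j: a(I_j)\ge n/K\}=O(K^{1/\theta'}).\tag{1}$$

### 2.1 The cheapest cover

**Definition 2.1.** An $s$-function $p$, not necessarily in the family, is *$W$-close* at $t$ if at most $W$ members of $S(t)$ lie strictly above $p(t)$ and at most $W$ non-members lie strictly below it.

A system is *$\varepsilon$-tight* if $m\ge1/\varepsilon$ and $a(I_j)\ge nm^{-\theta-\varepsilon}$ for all $j$. A *cover* of it is a set $P$ of $s$-functions such that in each interval some member of $P$ is $nm^{-\theta+\varepsilon}$-close at some time.

Tight systems exist for every $\varepsilon>0$. Let $\iota(\varepsilon)$ be the infimum of $\log|P|/\log m$ over all $\varepsilon$-tight systems and their covers. It can only increase as $\varepsilon$ decreases. Put
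$$\iota=\lim_{\varepsilon\to0}\iota(\varepsilon),\qquad \kappa=1-\iota .$$
An active function is $0$-close when it crosses the cut, so a random sample of $O(m^{\theta+\varepsilon}\log m)$ functions of the family gives a cover. Hence $\iota\le\theta$ and $\kappa>0$.

Fix a sequence of systems and covers that attains $\iota$ in the limit, and discard intervals so that $m=2^L$. All asymptotic notation refers to this sequence, with $L\to\infty$.

Let $w\ge2$ be the least activity of an interval. By tightness and (1), there is $W\ge w$ with
$$w,\ W=n2^{-\theta L+o(L)}$$
such that each interval $x$ has a *guide* $p_x$ that is $W$-close at some time $t_x\in x$. The set $P$ of guides has size at most $2^{\iota L+o(L)}$.

Make the intervals the leaves of a complete binary tree, in their natural order. Identify each node with the convex hull of its leaves, and write $|C|$ for the length of a node $C$. Any set of nodes of equal depth again forms a system in our class. Write $B_l$ for the ancestor at depth $l$ of the leaf or node under discussion. Unless stated otherwise, probabilities refer to a uniformly random leaf.

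### 2.2 Regularity of the tree

**Lemma 2.2.** *Put $\Delta_l=\log\big(a(B_l)/a(B_{l+r})\big)-\theta r$. For every $\delta>0$ and every sufficiently large fixed $r$,
$$\sum_l\mathbb E|\Delta_l|\le\delta L+o(L),$$
where $l$ runs over any residue class modulo $r$ in $[0,L-r]$. Moreover, with probability $1-o(1)$, we have $a(B_l)=n2^{-\theta l+o(L)}$ for all $l$.*

*Proof.* Restrict to $B_l$ and apply (1) to its $2^r$ descendants. The conditional probability that $\Delta_l<-\delta r/4$ tends to zero, uniformly, as $r\to\infty$. Also $\Delta_l\ge-r$. So for large $r$ the negative part of $\Delta_l$ has mean at most $\delta r/2$.

The sum of the $\Delta_l$ telescopes to at most $\log(n/w)-\theta(L-2r)=o(L)$. This proves the first claim. For the second, let $\delta\to0$ and $r\to\infty$ slowly, apply Markov's inequality, and use $w\le a(B_l)\le n$. ∎

The next lemma is the only place where the minimality of the cover is used.

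**Lemma 2.3.** *For every $\delta>0$ and every sufficiently large fixed $r$, one can assign to each $s$-function $p$ and each node $C$, of depth at most $L-r$ and divisible by $r$, a list $A(C,p)$ of descendants $r$ levels below $C$, so that:*

*(a) $|A(C,p)|\le2^{(\kappa+\delta)r}$.*

*(b) Membership of a given node in $A(C,p)$ is a semialgebraic condition on $p$ of complexity $O_r(1)$.*

*(c) Call a multiple $l$ of $r$ exceptional for a leaf $x$ if $B_{l+r}\notin A(B_l,p_x)$. The expected number of exceptional $l$ is at most $(\delta+o(1))L/r$.*

*Proof.* Choose $\varepsilon$ with $\iota(\varepsilon)>\iota-\delta/2$. Restrict to $C$, and put $W_C=a(C)2^{-\theta r}$.

By (F3), a sample of $O_r(1)$ functions estimates the number of functions strictly or weakly below any point to within $W_C$. Using the sample, we define a set $A'(C,p)$ of descendants that satisfies (b) and has the following two properties. It contains every descendant in which $p$ is somewhere $W_C$-close. In each of its members, $p$ is somewhere $3W_C$-close.

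First discard the descendants with activity less than $a(C)2^{-(\theta+\varepsilon/2)r}$. Then, while some $A'(C,p)$ contains more than $2^{(\kappa+\delta)r}$ remaining descendants, discard these too.

The second stage discards fewer than $(\delta/2)2^r$ nodes. Otherwise, for large $r$, these nodes would form an $\varepsilon$-tight system with a cover of size at most $2^{(\iota-\delta)r}$, contrary to the choice of $\varepsilon$.

Let $A(C,p)$ be what remains of $A'(C,p)$. Then (a) and (b) hold. By Lemma 2.2, for large $r$ the first stage discards $B_{l+r}$ with average probability at most $\delta/2+o(1)$. If $B_{l+r}$ is not discarded and $W\le W_{B_l}$, then $l$ is not exceptional, since closeness survives restriction. By Lemma 2.2 again, this inequality holds with average probability $1-o(1)$. ∎

**Lemma 2.4.** *There is a set of $(1-o(1))2^L$ leaves, called regular, with the following properties.*

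*(a) Every ancestor of a regular leaf has activity $w2^{\theta h+o(L)}$, where $h$ is its height.*

*(b) For any $p$, any node $C$ of depth $l$ and any $l'\ge l$, the regular leaves in $C$ with guide $p$ lie in at most $2^{\kappa(l'-l)+o(L)}$ nodes of depth $l'$.*

*Proof.* Part (a) is Lemma 2.2. Apply Lemma 2.3 with $\delta\to0$ and $r\to\infty$ slowly, and keep only leaves with $o(L/r)$ exceptional steps. A path from $C$ to depth $l'$ is specified by its set of exceptional steps, in at most $2^{L/r}$ ways, and by a choice at each step. There are at most $2^{(\kappa+\delta)r}$ choices at an ordinary step, and at most $2^r$ at an exceptional or partial step. ∎

## 3 An extension of the Lovász Lemma

The classical lemma bounds the exchange at a level between lines steeper and less steep than a fixed direction. We replace the fixed direction by a foliation built from arbitrarily many algebraic curves.

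### 3.1 Monomials and bundles

An $s$-function $f$ satisfies a squarefree polynomial equation with no factor that depends only on $t$. Let $\Sigma(f)\subset\mathbb C$ consist of the $O(1)$ zeros of its leading coefficient and its discriminant with respect to $y$.

The function $f$ extends holomorphically to any disk with real center that avoids $\Sigma(f)$. On an annulus about a real point $t_0$ that avoids $\Sigma(f)$, its restriction to $t>t_0$ extends to a holomorphic function of $z=(t-t_0)^{1/N}$. Here $N=N(s)$ is fixed, and we choose it to work for differences of two $s$-functions as well. The extensions are algebraic of bounded degree. Unless constant, they take each value $O(1)$ times.

**Lemma 3.1.** *Let $\varphi$ be holomorphic, zero-free and algebraic of bounded degree in $\rho_1<|z|<\rho_2$. There are $c\neq0$ and an integer $e=O(1)$ such that, for $4\rho_1\le|z|\le\rho_2/4$,
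$$\varphi(z)=cz^e(1+O(\epsilon_z)),\qquad z\varphi'(z)/\varphi(z)=e+O(\epsilon_z),$$
where $\epsilon_z=\rho_1/|z|+|z|/\rho_2$. If $\varphi$ is holomorphic in the whole disk $|z|<\rho_2$, then $e$ is its number of zeros there.*

*Proof.* By (F5), $z\varphi'/\varphi$ is bounded on $2\rho_1\le|z|\le\rho_2/2$. The constant term of its Laurent series is the winding number $e$. Cauchy's estimates bound the other terms, and termwise integration gives the formula for $\varphi$. ∎

Let $E$ bound the exponents that arise, and put $\eta=1/(100N)$.

**Definition 3.2.** A function $G$ is a *monomial* about $t_0$ on an interval $J\not\ni t_0$ if, throughout $J$,
$$G(t)=c|t-t_0|^e(1\pm\eta),\qquad (t-t_0)G'(t)/G(t)=e\pm\eta,$$
where $c\ne0$, $Ne\in\mathbb Z$ and $|e|\le E$. A *bundle* on $J$ is a finite set of $s$-functions, any two of which coincide on $J$ or differ by a monomial about one common center.

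The distinct members of a bundle are ordered, say $p_1<\dots<p_m$. Define $u(t,y)$ to equal $i$ on the graph of $p_i$. Let it be linear in $y$ between consecutive graphs, with slope $1$ below $p_1$ and above $p_m$. For a function $f$, put $u_f(t)=u(t,f(t))$.

**Lemma 3.3.** *For every $s$-function $f$, the function $u_f$ has $O(1)$ monotone pieces on $J$, regardless of the size of the bundle.*

*Proof.* Call a sequence *$T$-geometric* if it consists of a *pole* and of points on one side of it whose distances from the pole grow by factors of at least $T$. Every sufficiently large finite set of reals contains a long such sequence. Indeed, repeatedly halve its span, keep the more populous half, and record the opposite endpoint. Take a surviving point as the pole and thin out the recorded points.

Split $J$ into maximal pieces on which $u_f$ is constant or strictly monotone. Each closed strip between consecutive graphs contains $O(1)$ breakpoints, as does each outer region. At all but $O(1)$ breakpoints, $f-p_1$ is differentiable and $f$ is tangent to a level curve of $u$. So, if the lemma fails, there are arbitrarily long sequences of tangency times $t_j$ in pairwise disjoint closed strips $[p_j^-,p_j^+]$. We thin out such a sequence three times.

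First we make the distances of the $t_j$ from the center grow by a large constant factor $T$. This is immediate if the numbers $\log|t_j-t_0|$ occupy many unit intervals. Otherwise many $t_j$ lie in an interval on which $|t-t_0|$ is as nearly constant as we like. Choose a $T$-geometric sequence among them, take its pole as the new center, and shrink $J$ to the span of the other terms. All nonzero differences are now monomials of exponent $0$ about the new center.

Second, by the Erdős–Szekeres theorem, we make the strips monotone in $j$. After a translation and reflections, the center is $0$, the times are positive and increasing, and the strips go upward.

Third, fix $t^*\in J$ and make the heights $p_j^-(t^*)$ a $2$-geometric sequence. Its pole belongs to the first or the last strip. Let $p$ be the lower boundary of that strip.

The function $H=f-p$ has $O(1)$ singular points, and its nonzero branches have $O(1)$ zeros. By Lemma 3.1, it is a monomial, with coefficient $c$ and exponent $b$, on some $[t_{j-1},t_{j+3}]$ that avoids the first and last times.

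Let $i\in\{j,j+2\}$, and let $e^\pm$ be the exponents of $G^\pm=p_i^\pm-p$. Between $t_{i-1}$ and $t_{i+1}$, both positive ratios $H/G^\pm$ cross $1$ in the same direction. Since $T$ is large, $e^+$ and $e^-$ lie weakly on the same side of $b$. By tangency, at $t_i$ the number $tH'/H$ is a convex combination of the two numbers $t(G^\pm)'/G^\pm$. Distinct exponents differ by at least $1/N$, so one of $e^\pm$ equals $b$.

Let $p_i^*$ be the corresponding boundary. Since its ratio crosses $1$, we have $p_i^*-p=ct^b(1\pm5\eta)$ throughout $J$. But at $t^*$ the values of $p_j^*-p$ and $p_{j+2}^*-p$ differ by a factor of at least $2$. This is a contradiction. ∎

**Lemma 3.4 (Lovász Lemma for bundles).** *Consider a generic family of $n$ $s$-functions, a bundle on $J$, and $W\ge2$. Take disjoint intervals $[t,t']\subset J$, each with $d(t,t')\ge7W$ and with a member of the bundle that is $W$-close at both ends. The number of these intervals is $O(n/W)$.*

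*Proof.* Split each $u_f$ into $O(1)$ pieces, each declared *rising* (nondecreasing) or *falling* (nonincreasing). Let $U(t)$ count the rising members of $S(t)$. For $t<t'$, let $z$ be the number of functions with a piece ending in $[t,t']$. Call the other functions *unbroken*.

An unbroken rising function cannot enter $S$ while an unbroken falling function leaves it. Their values would be tied at both times, and ties are broken consistently. Hence always $U(t')\le U(t)+z$.

Now let $[t,t']$ be one of the given intervals, with bundle member $p$. All but $2W+2$ of the leaving functions go from strictly below $p$ to weakly above it, so they are rising if unbroken. Likewise, all but $2W+2$ of the entering functions are falling if unbroken. Therefore
$$U(t')\le U(t)-d(t,t')+4W+4+2z\le U(t)-W+2z.$$
Sum over the given intervals and the gaps between them. The numbers $z$ add up to $O(n)$, and $0\le U\le n$. ∎

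### 3.2 Guides do not form bundles

To use Lemma 3.4, we need visits by the same guide at which the sets $S(t)$ are far apart. This takes some care, since for curves $S(t)$ may return to an earlier value.

**Lemma 3.5.** *Let $C$ be a node of height $h$ that contains a regular leaf. Let $t_0\in C$ and $w\le\rho\le w2^{o(L)}$. At most $2^{\theta h+o(L)}$ leaves of $C$ contain a time $t$ with $d(t,t_0)\le\rho$.*

*Proof.* Restrict to $C$. Let a point conflict with the members of $S(t_0)$ above it and the non-members below it. In any subfamily, a conflict-free vertex is a vertex of the upper envelope of the members, a vertex of the lower envelope of the non-members, or a common point of the two envelopes. By (F1), (F2) and Lemma 2.4(a), at most $w^22^{\theta h+o(L)}$ vertices have $O(\rho)$ conflicts.

In a leaf as in the statement, grow an interval around $t$ until its activity first reaches $w$. Throughout this interval $d(\cdot,t_0)=O(\rho)$. The active functions start in distinct positions and all cross the cut, so they make $\Omega(w^2)$ swaps within $w$ places of the cut. These give $\Omega(w^2)$ vertices over this leaf with $O(\rho)$ conflicts. ∎

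**Lemma 3.6.** *Let $Y$ be a set of at least $2^{h-o(L)}$ regular leaves in a node of height $h=\Theta(L)$, with at most $2^{\iota h+o(L)}$ distinct guides. Then two leaves $x,x'\in Y$ have the same guide and satisfy $d(t_x,t_{x'})\ge7W$.*

*Proof.* Suppose not. Measure the distance between leaves by $d(t_x,t_{x'})$, and put $\rho_j=7WT^j$ with $T=4\sigma+5$.

We use standard region growing. Pick a remaining leaf and an index $j\le\sqrt L$ such that, among the remaining leaves, its $\rho_{j+1}$-ball has at most $2^{\sqrt L}$ times the size of its $\rho_j$-ball. Declare the smaller ball a *cluster*, remove the larger ball, and repeat.

Each round exhausts a guide, so there are at most $2^{\iota h+o(L)}$ clusters. For some $j$, the clusters with that index hold at least $2^{h-o(L)}$ leaves. Keep only these. They have radius $\rho=\rho_j=w2^{o(L)}$, and their centers are more than $T\rho$ apart.

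List the kept leaves from left to right, recording their clusters. No two clusters form an alternation of length $2\sigma+2$. Indeed, let $S_1,S_2$ be the sets at their centers. Each set along the alternation differs from its center in at most $2\rho$ elements. So some $f\in S_1\setminus S_2$ and $g\in S_2\setminus S_1$ agree with the centers at all these times, and they swap more than $2\sigma$ times, which is impossible. By (F1), the recorded cluster changes at most $2^{\iota h+o(L)}$ times.

Put $h'=\lfloor\kappa h/2\rfloor$. At least $2^{h-h'-o(L)}$ nodes of height $h'$ contain at least $2^{h'-o(L)}$ kept leaves each. By Lemma 3.5, each such node meets two clusters, and so contributes a change. Since $1-\kappa/2>\iota$, this is a contradiction. ∎

Fix $0<\gamma<1/2$ and $L_1=(1-\gamma)L+O(1)$. Call the nodes of depth $L_1$ *boxes*.

**Lemma 3.7.** *Let $Y$ be a set of at least $2^{L-1}$ regular leaves, labeled so that each box contains at most $2^{o(L)}$ labels. For each box, fix a center outside it. Then at least a quarter of the boxes $B$ contain two leaves of $Y$ with the same label whose guides $p_B,q_B$ have the following property: on $B$, the difference $G_B=q_B-p_B$ is neither identically zero nor a monomial about the center.*

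*Proof.* Otherwise, at least $2^{L-2}$ leaves of $Y$ lie in boxes where the guides of each label form a bundle. Put $h=\lfloor(1-\theta)\gamma L/2\rfloor$. By Lemma 2.4(b), the regular leaves give at most
$$2^{\iota L+\kappa(L-h)+o(L)}=2^{L-h}\,2^{\iota h+o(L)}$$
pairs $(B_{L-h},p_x)$. After deleting $o(2^L)$ leaves, we may thus assume that every node of height $h$ has at most $2^{\iota h+o(L)}$ guides.

In one of our boxes $B$, some label has at least $2^{\gamma L-o(L)}$ leaves. So at least $2^{\gamma L-h-o(L)}$ nodes of height $h$ in $B$ contain at least $2^{h-o(L)}$ of them each. Lemma 3.6 supplies an interval in each such node. After restricting to $B$, Lemma 3.4 bounds the number of these intervals by $O(a(B)/W)=2^{\theta\gamma L+o(L)}$. This contradicts the choice of $h$. ∎

### 3.3 Two counting principles

Say that $p_B$ *predicts* a quantity from depth $l$ with $g$ guesses if the quantity lies in a set of $g$ values depending only on $(B_l,p_B)$. The rule that gives the set is the same for all boxes.

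**Lemma 3.8.** *Let $l<l'\le L_1$ and $g\le2^{\kappa(l'-l)-2\gamma L}$. For any rule, $p_B$ predicts $B_{l'}$ from depth $l$ with $g$ guesses for only $o(2^{L_1})$ boxes. The same holds for $q_B$.*

*Proof.* Each such box contains a regular leaf whose guide makes a correct guess. By Lemma 2.4(b), the number of these leaves is at most
$$2^{\iota L+\kappa l}\cdot g\cdot2^{\kappa(L-l')+o(L)}\le2^{L-2\gamma L+o(L)}.\qquad∎$$

For $p\in P$, let $\nu(p,\xi,\rho)$ count the guides $p'$ with $|p'(\xi)-p(\xi)|\le\rho$. This is nondecreasing in $\rho$ and lies between $1$ and $2^L$. Consequently, for fixed $Q\ge2$ and any $0<\delta\le1$,
$$\{u>0:\ \nu(p,\xi,Qu)\ge(1+\delta)\,\nu(p,\xi,u/Q)\}\quad\text{meets }O(L/\delta)\text{ intervals }[2^j,2^{j+1}).\tag{2}$$

## 4 The case of lacunary systems

**Lemma 4.1.** *For every $\varepsilon>0$, every lacunary system has an interval with $a(I)=O(nm^{-1+\varepsilon})$.*

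*Proof.* Assume that $\theta<1$ for the lacunary class. Normalize as in Definition 1.2, and use the center $0$ for all boxes. Let $M$ be a large constant, and put $\gamma=\kappa/(10M)$ and $l_i=\lfloor iL_1/M\rfloor$. We apply Lemma 3.7 to all regular leaves, with labels specified below. We repeatedly discard $o(2^{L_1})$ boxes, and write $p,q,G$ for $p_B,q_B,G_B$.

*Locating the zeros.* The *ring* of a node $C$ is $\{t\in\mathbb C:|t|\in C\}$. We may assume that no $B_{l_{i+1}}$ is the first or last descendant of $B_{l_i}$ at its depth. By Lemma 3.8 with $l=0$, we may also assume that the ring of $B_{l_1}$ avoids $\Sigma(p)\cup\Sigma(q)$.

Over this ring, $G$ is a holomorphic function of $z=t^{1/N}$, with at most $M-3$ zeros if $M$ is large enough. It has a zero over the ring of $B_{l_{M-1}}$, since otherwise it would be a monomial on $B$ by Lemma 3.1. Hence, for some $1\le i\le M-2$, all its zeros over the ring of $C=B_{l_i}$ lie over the ring of $C'=B_{l_{i+1}}$. Call them $z_1,\dots,z_\mu$, where $\mu\ge1$.

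Fix points $a$ and $b$ in middle leaves of the first and last depth-$l_{i+1}$ descendants of $C$. Put $u=|G(a)|$ and $v=|G(b)|$. Lemma 3.1, applied to $G/\prod(z-z_j)$, gives
$$u\asymp|c|\,a^{e/N}\prod|z_j|,\qquad v\asymp|c|\,b^{(e+\mu)/N}.$$
So the point $t^*=(\prod|z_j|)^{N/\mu}\in C'$ satisfies $t^*\asymp\Phi(u,v)$, where
$$\Phi(u,v)=\big(u\,v^{-1}\,b^{(e+\mu)/N}a^{-e/N}\big)^{N/\mu}.$$
Given $C$, there are $O(1)$ possible functions $\Phi$.

*The labels.* Let $\rho_j(p,\xi)$ be the least $\rho$ with $\nu(p,\xi,\rho)\ge2^{j\gamma L}$, for the $O(1)$ integers $j\ge0$ for which it exists. A number in $[0,\infty]$ is *near* a node if it is within a factor $L$ of a point of the node. Otherwise it is *far left* or *far right*. A number is near $O(\log L)$ nodes of any one depth.

The label of a leaf $x$ records, for all $i,\Phi,j,j'$, whether
$$\Phi\big(\rho_j(p_x,a),\rho_{j'}(p_x,b)\big)$$
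is far left of, near, or far right of $B_{l_{i+1}}$, or is undefined. There are $O(1)$ labels, and they do not depend on the choice of pairs.

*Predicting the scales.* Suppose that $\nu(q,a,u/4)\ge2^{-\gamma L}\nu(p,a,2u)$. Then $\nu(p,a,2u)\ge(1+2^{-\gamma L})\nu(p,a,u/2)$. By (2), $p$ predicts $\lfloor\log u\rfloor$ from depth $l_i$ with $2^{\gamma L+o(L)}$ guesses.

Otherwise some $j$ satisfies $\nu(q,a,u/4)<2^{j\gamma L}\le\nu(p,a,2u)$, and so
$$u/4<\rho_j(q,a)\le3u,\qquad \rho_j(p,a)\le2u.\tag{3}$$
In this case $q$ predicts $\lfloor\log u\rfloor$. The same alternative holds with $p$ and $q$ exchanged, and at $b$.

A guide that predicts both $\lfloor\log u\rfloor$ and $\lfloor\log v\rfloor$ predicts $C'$ with $2^{2\gamma L+o(L)}$ guesses. By Lemma 3.8 we may discard those boxes. By symmetry, assume that $p$ predicts only $\lfloor\log v\rfloor$ and $q$ predicts only $\lfloor\log u\rfloor$.

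Then (3) holds, and so does its counterpart at $b$, with $p,q$ exchanged and some index $j'$. Therefore
$$\Phi\big(\rho_j(q,a),\rho_{j'}(q,b)\big)=\Omega(t^*),\qquad \Phi\big(\rho_j(p,a),\rho_{j'}(p,b)\big)=O(t^*).$$
The first number is not far left of $C'$, and the second is not far right of it. The labels agree, so both are near $C'$. Thus $p$ predicts $C'$ with $O(\log L)$ guesses. This holds for a constant fraction of the boxes and there are $O(1)$ choices of $i$, contrary to Lemma 3.8. ∎

## 5 The case of general systems

Now assume that $\theta<1$ for the class of all systems.

**Organization of this section.** Section 5.1 uses the lacunary case to control the lengths of nodes. Section 5.2 describes the differences $G_B$ using little information. Section 5.3 derives the contradiction, and Section 5.4 states the resulting bounds.

### 5.1 Deep nodes

A descendant $D$ of $C$ is *$Q$-deep* in $C$ if its distance from each endpoint of $C$ is at least $Q|D|$.

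**Lemma 5.1.** *Fix $Q\ge1$ and $\delta>0$. For every sufficiently large fixed $r$, the probability that $B_{l+r}$ is not $Q$-deep in $B_l$, averaged over $l$ in any residue class modulo $r$, is at most $\delta+o(1)$. If $r=\Theta(L)$, this probability is $o(1)$ for each $l$.*

*Proof.* Consider the descendants of $C$ that are too near its left endpoint. Across each of them, the distance from that endpoint grows by a factor of at least $1+1/Q$. A symmetric statement holds on the right. So the descendants $r$ levels below $C$ that are not deep split into $O(Q)$ lacunary systems.

Choose $\theta<\theta_1<\theta_2<1$. By Lemma 4.1, only $O(Q2^{\theta_2r})$ of these descendants have activity at least $a(C)2^{-\theta_1r}$. Lemma 2.2 shows that descendants of smaller activity are rare, in both senses required. ∎

### 5.2 The difference of two guides

Put $\alpha=(1-\theta)/20$. Choose further constants in the order
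$$M,\quad\delta_0,\quad r_0,\quad h,\quad R,\quad\delta,\quad r,\quad\beta,\quad\gamma .$$
The Latin letters denote integers that are sufficiently large in terms of the earlier constants, and the Greek letters are sufficiently small. We require that $r_0$ divide $h$, $R$ and $r$. Take $L_1$ divisible by $Mr$, and put $l_i=iL_1/M$.

Apply Lemma 2.3 twice, with $(\delta_0,r_0)$ and with $(\delta,r)$. Let $Y$ consist of the regular leaves with at most $10\delta_0L/r_0$ and $10\delta L/r$ exceptional steps, respectively. Then $|Y|\ge2^{L-1}$.

Label a leaf $x$ by its lists $A(B_l,p_x)$ from the second application, for all multiples $l<L_1$ of $r$. By (F4), each box contains $L^{O(1)}$ labels. Apply Lemma 3.7, with the center of a box $B$ at distance $|B|$ to its left. Write $x_B$ for the midpoint of $B$, and similarly for other nodes.

**Lemma 5.2.** *There are a set $\mathcal B$ of $\Omega_M(2^{L_1})$ boxes, a set of at least $(1-\alpha)M$ indices $i$, called clean, and integers $1\le e_i\le E$ with the following property. For $B\in\mathcal B$ and clean $i$, there is $c_i=c_i(B)\ne0$ such that
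$$G_B(t)=c_i(x_B-t)^{e_i}\big(1+O(L^{-2})\big)\quad\text{for }|B_{l_{i+1}}|\le|t-x_B|\le3|B_{l_i}|.\tag{4}$$
Moreover, each of $p_B$ and $q_B$ predicts $c_i$ from depth $l_i$ with $2^{5\beta L}$ guesses.*

*Proof.* Nodes of equal depth are disjoint, so
$$\mathbb E\big[\,|B_{l+j}|/|B_l|\,\big]\le2^{-j}.\tag{5}$$
After discarding $o(2^{L_1})$ boxes, we may therefore assume that $|B_{l_{i+1}}|\le2^{-L/(4M)}|B_{l_i}|$ for all $i$. By Lemma 3.8, we may assume that $B_{l_1}$ contains the real part of no point of $\Sigma(p_B)\cup\Sigma(q_B)$. By Lemma 5.1, we may assume that $B_{l_2}$ is $1$-deep in $B_{l_1}$.

Thus $G_B$ is holomorphic in the disk of radius $|B_{l_2}|$ about $x_B$, and has $O(1)$ zeros there. It has a zero within distance $|B_{l_{M-1}}|$ of $x_B$. Otherwise (F5) would make it a monomial of exponent $0$ on $B$.

Call $i\in[3,M-3]$ clean if $G_B$ has no zero with $|B_{l_{i+2}}|<|t-x_B|<|B_{l_{i-1}}|$. Each zero spoils at most three indices, so all but $O(1)\le\alpha M$ indices are clean. For a clean index, Lemma 3.1 gives (4) with $e_i\ge1$, and we round $|c_i|$ to a power of $1+L^{-2}$. Keep the most common set of clean indices and exponents.

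It remains to predict $c_i$. Fix a clean $i$, and put $C=B_{l_i}$, $e=e_i$ and $Q=4^E+1$. Call $u$ a *branching scale* of $p$ at $\xi$ if $\nu(p,\xi,Qu)\ge2\nu(p,\xi,u/Q)$. If two guides differ at $\xi$ by an amount in $[u/2,4^Eu]$, then $u$ is a branching scale of the one with the smaller value of $\nu(\cdot,\xi,u/Q)$.

First take $\xi$ at distance $|C|$ to the left of $C$. The number $|G_B(\xi)|\asymp|c_i||C|^e$ is a branching scale of one of the two guides. By (2), that guide predicts $c_i$ with $L^{O(1)}$ guesses. We treat the boxes where it is $q_B$; the others are symmetric.

Put $j=\lfloor\beta L\rfloor$. By Lemma 5.1, assume that $B_{l_i+2j}$ is $10$-deep in $B_{l_i+j}$. Let $p$ guess every rounded value $c$ for which there are distinct descendants $D,D'$ of $C$, at depth $l_i+2j$, such that $|c||x_D-x_{D'}|^e$ is a branching scale of $p$ at $2x_D-x_{D'}$. By (2), these are at most $2^{4\beta L+o(L)}$ guesses.

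Suppose that boxes $B,B'$ share $C$, the guide $q$ and the value $c_i$, but lie in different nodes of depth $l_i+j$. Let $D,D'$ be their ancestors at depth $l_i+2j$. Put $\rho=|x_D-x_{D'}|$ and $\xi=2x_D-x_{D'}$. By depth, the distances from $\xi$ to $x_B$ and $x_{B'}$ are $(1\pm0.05)\rho$ and $(2\pm0.05)\rho$. Hence (4) gives
$$|p_B(\xi)-p_{B'}(\xi)|=|G_B(\xi)-G_{B'}(\xi)|\in[u/2,\,4^Eu],\qquad u=|c_i|\rho^e.$$
So one of $p_B,p_{B'}$ guesses $c_i$.

It follows that, for given $(C,q,c_i)$, all boxes in which $p_B$ fails lie in one node of depth $l_i+j$. In these boxes $q_B$ predicts that node with $L^{O(1)}$ guesses. Since $\gamma$ is small in terms of $\beta$, Lemma 3.8 lets us discard them. ∎

### 5.3 The entropy of a guide

From now on $B$ is uniformly distributed in $\mathcal B$, and $p=p_B$, $q=q_B$. The Shannon entropy of $p$ is at most $\log|P|\le\theta L+o(L)$. The next lemma therefore gives the desired contradiction.

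**Lemma 5.3.** *For large $L$, we have $H(p)\ge(1-10\alpha)L$.*

*Proof.* Let the *history* $\mathcal H_l$ consist of:

- the node $B_l$;
- the common lists $A(B_{l'},p)=A(B_{l'},q)$ for multiples $l'\le l$ of $r$ with $l'<L_1$;
- the coefficients $c_i$ for clean $i$ with $l_i\le l$.

Between consecutive multiples of $r$, the history gains only the path.

*Step 1: the next nodes are almost independent of each guide.* The lists are functions of the path and $p$. The chain rule and Lemma 5.2 give
$$\sum_{l<L_1}H(B_{l+1}\mid\mathcal H_l,p)\ge H(B)-H(p)-5M\beta L\ge(\kappa-\delta)L,\tag{6}$$
where we used $H(B)=L_1-O_M(1)$ and $H(p)\le\iota L+o(L)$.

On the other hand, a step of length $r$ can be encoded by saying whether it is exceptional and, if it is not, giving a position in the list. Thus
$$\sum_{l<L_1}H(B_{l+1}\mid\mathcal H_l)\le(\kappa+\delta)L+10\delta L+L/r.$$
Subtracting, $\sum_l I(B_{l+1};p\mid\mathcal H_l)\le13\delta L$. The same argument applies to $q$.

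All averages below are over multiples $l$ of $r_0$ in $[0,L_1-R]$. By the chain rule,
$$I(B_{l+R};p\mid\mathcal H_l)\ \text{ and }\ I(B_{l+R};q\mid\mathcal H_l)\ \text{ have average }O(\delta R+R^2/r).\tag{7}$$
The second term accounts for ranges $[l,l+R]$ that contain a multiple of $r$ in their interior.

*Step 2: most depths are good.* Put $\epsilon=2^{-(1-\alpha)h}$. Given $\mathcal H_l$, call a possible value $D$ of $B_{l+R}$ a *witness* if it has two properties. It is $(1/\epsilon)$-deep in its ancestor at depth $l+r_0$. Also, conditioning on $B_{l+R}=D$ changes the law of $p$, and that of $q$, by at most $\epsilon$ in total variation.

By Lemma 5.1, (7) and Pinsker's inequality, $B_{l+R}$ is a witness with average probability at least $1-2\alpha$. Passing from a uniform box to $\mathcal B$ multiplies probabilities by only $O_M(1)$.

Let $D^-$ and $D^+$ be the leftmost and rightmost witnesses, when witnesses exist. Let $f_l$ be the probability that $B_{l+r_0}$ contains one of them. Encode $B_{l+r_0}$, given $(\mathcal H_l,p)$, by first using two bits to name one of three cases. If it contains $D^-$ or $D^+$, one further bit suffices. Otherwise give its position in the list for $(\delta_0,r_0)$, or use $r_0$ bits if the step is exceptional. By (6),
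$$(\kappa-\delta)L\le3L/r_0+(\kappa+11\delta_0)L-\kappa r_0\sum_l f_l .$$
So the average of $f_l$ is at most $\alpha$.

Call $l$ *good* if:

1. $[l,l+R]\subset[l_i,l_{i+1}]$ for a clean $i$;
2. $B_{l+r_0}$ lies strictly between $D^-$ and $D^+$;
3. $|B_{l+h}|\le\epsilon|B_{l+r_0}|$;
4. given $\mathcal H_l$, conditioning on $B_{l+h}$ changes the law of $p$ by at most $\epsilon$.

Condition 1 fails for at most a fraction $\alpha+o(1)$ of the depths. Condition 2 fails with average probability at most $3\alpha$. Conditions 3 and 4 fail with average probability at most $\alpha$ each, by (5) and (7).

Hence, in some residue class modulo $h$, the expected number of good depths is at least $(1-7\alpha)L_1/h$. From now on we use only this class. Whether $l$ is good is determined by $(\mathcal H_l,B_{l+h})$, and hence by $\mathcal H_{l+h}$.

*Step 3: noisy observations.* For good $l$, with $i$ as in condition 1, define
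$$\rho_l=x_{D^+}-x_{D^-},\qquad \xi_l=x_{D^-}-\rho_l,\qquad y_l(f)=\frac{f(\xi_l)}{c_i\,\rho_l^{e_i}} .$$
These depend only on $\mathcal H_l$. They satisfy
$$\rho_l\le|B_l|,\qquad |B_{l+h}|\le\epsilon\rho_l,\qquad|D^\pm|\le\epsilon\rho_l.\tag{8}$$
For every box with this history for which $l$ is good, or which lies in $D^-$ or $D^+$, (4) gives
$$y_l(q)-y_l(p)=\Big(\frac{x_B-\xi_l}{\rho_l}\Big)^{e_i}+O(L^{-2}),\tag{9}$$
and the fraction lies in $[1/2,3]$.

For good $l$, let $Z_l$ be $y_l(p)$ plus an independent noise, uniform in $[0,1]$. For other $l$, let $Z_l$ be a blank.

*Step 4: translation invariance.* Condition on a value of $\mathcal H_l$ for which $l$ can be good. This determines the earlier good depths and their maps $y_{l'}$. Let $\mathbf y(f)$ be the vector of the earlier values $y_{l'}(f)$, followed by $y_l(f)$. Let $\mu_p$ and $\mu_q$ be the laws of $\mathbf y(p)$ and $\mathbf y(q)$ after adding independent uniform noise to each coordinate.

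If $l'$ is the $j$-th most recent good depth, then $|B_l|\le\epsilon^j\rho_{l'}$ by (8). So, as $B$ varies in $B_l$, the $l'$-coordinate of $\mathbf y(q)-\mathbf y(p)$ varies by $O(\epsilon^j+L^{-2})$. The last coordinate is $1+O(\epsilon)$ if $B\subset D^-$, and $2^{e_i}+O(\epsilon)$ if $B\subset D^+$.

Thus, given $B\subset D^\pm$, the vector $\mathbf y(q)-\mathbf y(p)$ is within $\ell_1$-distance $O(\epsilon)$ of a fixed vector $\mathbf v^\pm$, where
$$\mathbf v^+-\mathbf v^-=(0,\dots,0,v),\qquad v=2^{e_i}-1\ge1 .$$
These implied constants depend only on $s$.

Translating the uniform law on a unit cube changes it, in total variation, by at most the $\ell_1$-norm of the translation. Since $D^\pm$ are witnesses, $\mu_q$ is within $O(\epsilon)$ of the translate of $\mu_p$ by $\mathbf v^-$, and also of its translate by $\mathbf v^+$. So $\mu_p$ is within $O(\epsilon)$ of its own translate by $v$ in the last coordinate. By condition 4, this remains true after conditioning on any value of $B_{l+h}$ that makes $l$ good.

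*Step 5: counting the information.* Fix such a value of $B_{l+h}$. Let $g$ be the conditional density of $Z_l$ given the earlier observations, and put $\tau=\|g(\cdot+v)-g\|_1$. By Step 4, $\mathbb E\tau=O(\epsilon)$. For every $y$,
$$\int_y^{y+v}g=\int_y^\infty\big(g-g(\cdot+v)\big)\le\tau .$$
The density $g$ is a convolution with the uniform law on $[0,1]$, so $g(z)\le\int_{z-1}^{z+1}g\le2\tau$. By Jensen's inequality, the conditional differential entropy of $Z_l$ is at least
$$\log(1/\epsilon)-O(1)\ge(1-2\alpha)h.$$
If $p$ is also given, only the noise remains, and it has differential entropy $0$.

The conditionings below increase with $l$, and each includes the preceding observation. Hence the chain rule gives
$$H(p)\ \ge\ \sum_l I\big(p;Z_l\mid\mathcal H_l,B_{l+h},(Z_{l'})_{l'<l}\big)\ \ge\ (1-7\alpha)(1-2\alpha)L_1\ \ge\ (1-10\alpha)L.\qquad∎$$

### 5.4 The complexity of the $k$-level of $\mathcal A(\Lambda)$

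Since $1-10\alpha>\theta$, the assumption $\theta<1$ is false. We have proved the following.

**Theorem 5.4.** *For all $s$ and $\varepsilon>0$, every system of $m$ intervals for $n$ $s$-functions has an interval with $O_{s,\varepsilon}(nm^{-1+\varepsilon})$ active functions.*

**Theorem 5.5.** *Let $f_1,\dots,f_n$ be univariate semialgebraic functions of bounded description complexity, possibly partial or discontinuous. Treat undefined values as $+\infty$ and break ties by index. For every $k$ and $\varepsilon>0$, the set of the $k$ lowest functions changes $O(n^{1+\varepsilon})$ times. The constant depends only on $\varepsilon$ and the description complexity.*

*Proof.* Choose one time in each maximal interval, possibly a single point, on which the set is constant. Replace $+\infty$ by a large constant. Make each function continuous by linear interpolation near its $O(1)$ discontinuities, keeping its values at the chosen times. Then add tiny generic constants that increase with the index.

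This gives a generic family of $s$-functions, with $s=O(1)$, that has the same sets at the chosen times. Enclose the changes of $S(t)$ in disjoint short intervals. Each has activity at least $2$, so Theorem 5.4 bounds their number. ∎

For example, the set of $k$ nearest neighbors of an algebraically moving point, among $n$ moving semialgebraic objects, changes $O(n^{1+\varepsilon})$ times when the dimension and all degrees are bounded. Likewise, a level of $n$ such surfaces in $\mathbb R^d$ has complexity $O(n^{1+\varepsilon})$ within the vertical curtain over any curve of bounded degree.

Finally, the technique of Agarwal, Aronov, Chan and Sharir [AACS98] gives a $k$-sensitive bound.

**Theorem 5.6.** *Let $\Lambda$ be a set of $n$ $t$-monotone algebraic arcs of degree at most $s$ in general position, any two meeting at most $\sigma$ times. For $1\le k<n$ and $\varepsilon>0$, the complexity of the $k$-level of $\mathcal A(\Lambda)$ is
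$$O_{s,\varepsilon}\big(k^{1+\varepsilon}\lambda_{\sigma+2}(n/k)\big)=O_{s,\varepsilon}(n^{1+\varepsilon}).$$*

*Proof.* A crossing at level $k$ changes the set of the $k+1$ lowest arcs. So Theorem 5.5 gives $O(n^{1+\varepsilon})$ for every level.

There are $O(k^2\lambda_{\sigma+2}(n/k))$ vertices at levels at most $4k$ [CS89, SA95]. Cut the plane into $O(\lambda_{\sigma+2}(n/k))$ vertical slabs, each containing at most $k^2$ of these vertices and at most $k$ endpoints.

Consider an arc that reaches level at most $k$ in a slab. Either it has an endpoint there, or it enters the slab at level at most $4k$, or it passes through at least $k$ of these vertices. Hence there are $O(k)$ such arcs. They determine the $k$-level in the slab, so it has $O(k^{1+\varepsilon})$ vertices there. ∎

## 6 Discussion

The exponent of the level problem for plane algebraic curves is $1$ in every degree. By Tóth's construction, the factor $n^\varepsilon$ cannot be replaced by a power of $\log n$, even for lines. By [HL26], bounded degree cannot be replaced by a bound on the number of pairwise intersections. Our proof is by contradiction and gives no explicit dependence on $\varepsilon$.

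We do not obtain a new bound for an entire level of surfaces in three dimensions, the setting of [SZi19]. We expect $O(n^{d-1+\varepsilon})$ for algebraic surfaces of bounded degree in $\mathbb R^d$. Two steps of our proof are specific to the plane. Lemma 3.1 describes a difference by one coefficient and one exponent over long ranges of scales. Lemma 3.4 uses the fact that a curve can cross a foliation in only two directions. Finding analogs of these steps for surfaces is a natural next problem.
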